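\documentclass[reqno]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\Le}{\mathcal L}
\newcommand{\I}{\mathcal I}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[A converse to the Bargmann--Fock extension theorem]
{A converse to the $L^2$ extension theorem for hypersurfaces in Bargmann--Fock spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We settle the question of whether the density conditions of Ortega-Cerd\`a, Schuster and Varolin for interpolating and sampling hypersurfaces in $\C^n$ are necessary. An interpolating hypersurface, with arbitrary singularities, has upper density less than one as soon as a single non-zero function of the Bargmann--Fock space vanishes on it. For $n\geqslant2$ this hypothesis cannot be dropped. The density condition for sampling is not necessary when $n\geqslant2$, and we replace it by a necessary and sufficient one. In addition, we determine all weights with bounded Levi form for which $\bar\partial$ has closed range on functions.
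\end{abstract}

\maketitle

\section{Introduction}

Let $W\subset\C^n$ be a reduced complex hypersurface and $\varphi$ a real function on $\C^n$. The interpolation problem asks when the holomorphic functions on $W$ that are square integrable against $e^{-\varphi}$ have entire extensions with the same property. The sampling problem asks when the norm of an entire function is comparable to its norm on $W$.

We begin with some notation. Put $\omega=\ddb|z|^2$. We call $\varphi\in C^2(\C^n)$ a \emph{Fock weight} if
\[
 m_1\omega\leqslant\ddb\varphi\leqslant m_2\omega
\]
for some constants $m_1,m_2>0$. Let $\sigma$ be the area measure of $W$, and write
\[
 \|F\|_\varphi^2=\int_{\C^n}|F|^2e^{-\varphi}dV,\qquad
 \|f\|_W^2=\int_W|f|^2e^{-\varphi}d\sigma .
\]
The corresponding spaces of holomorphic functions are $A^2(\varphi)$ and $A^2(W,\varphi)$. The hypersurface is \emph{interpolating} if every element of $A^2(W,\varphi)$ is the restriction of an element of $A^2(\varphi)$. It is \emph{sampling} if $C^{-1}\|F\|_\varphi\leqslant\|F\|_W\leqslant C\|F\|_\varphi$ on $A^2(\varphi)$.

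Let $T$ be an entire function generating the ideal of $W$. For $u\in L^1_{\rm loc}$, denote by $u_{[r]}(z)$ the mean of $u$ over the ball $B(z,r)$, and set $\Le_\xi u=\sum u_{j\bar k}\xi_j\bar\xi_k$. The upper and lower densities of $W$ are defined by
\[
 D(z,r)=\max_{|\xi|=1}\frac{\Le_\xi(\log|T|^2)_{[r]}(z)}{\Le_\xi\varphi_{[r]}(z)},
\]
\[
 D^+(W)=\limsup_{r\to\infty}\sup_zD(z,r),\qquad
 D^-(W)=\liminf_{r\to\infty}\inf_zD(z,r).
\]
A smooth hypersurface is \emph{uniformly flat} if it has a tubular neighborhood of constant radius.

\begin{theorem}[Ortega-Cerd\`a--Schuster--Varolin \cite{OSV}]\label{thm:osv}
Let $\varphi$ be a Fock weight and $W$ a uniformly flat hypersurface. If $D^+(W)<1$, then $W$ is interpolating. If $D^-(W)>1$, then $W$ is sampling.
\end{theorem}

For $n=1$ both conditions are necessary as well as sufficient. This is due to Seip and Seip--Wallst\'en \cite{Seip,SW} for the Gaussian weight, and to Berndtsson--Ortega-Cerd\`a and Ortega-Cerd\`a--Seip \cite{BO,OS} in general. For $n\geqslant2$, necessity was left open in \cite{OSV}. Pingali and Varolin \cite{PV1,PV2} extended the interpolation theorem to a class of singular hypersurfaces and showed that uniform flatness is not necessary. Necessary conditions for discrete sets were found by Lindholm \cite{Lin} and by Gr\"ochenig--Haimi--Ortega-Cerd\`a--Romero \cite{GHOR}. As far as we know, the necessity of the density conditions for hypersurfaces has remained undecided.

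In one variable, one interpolates data supported at a single point and applies Jensen's formula to the resulting peak functions. A hypersurface of positive dimension carries no such data. Moreover, $D^+(W)<1$ is an inequality between hermitian forms, so it has to be proved in every complex direction.\\

The question is a converse problem in $L^2$ theory, since it asks to recover positivity of curvature from an existence theorem. Li, Meng, Ning and Zhou \cite{LMNZ} recently proved that Skoda's division estimates for one non-zero function force the weight to be plurisubharmonic. Our argument has parallels with that paper. In \cite[Section 5]{LMNZ}, an existence theorem is turned into a bound for the distance from a non-holomorphic multiple of a holomorphic function to the Bergman space. This bound is then applied to the extremal function of a point evaluation. In \cite[Section 3]{LMNZ}, the Levi form is read off from probability measures concentrated at a point. We have no auxiliary weights with which to produce such concentration, but the distance bound turns out to produce it by itself.

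The first main result requires neither smoothness nor flatness, and the restriction map is not assumed to be bounded.

\begin{theorem}\label{thm:main}
Let $\varphi$ be a Fock weight and $W\subset\C^n$ an interpolating hypersurface. Assume that some non-zero function in $A^2(\varphi)$ vanishes on $W$. Then $D^+(W)<1$.
\end{theorem}

For sampling, the lower density has to be replaced by another invariant.

\begin{definition}
For a continuous function $\psi$ on $\C^n$, set
\[
 \delta_\psi(a,R)=\psi(a)-\sup\{v(a):v\text{ plurisubharmonic on }B(a,R),\ v\leqslant\psi\}
\]
and $\delta_\psi(R)=\inf_a\delta_\psi(a,R)$. The \emph{excess} of $\psi$ is
$E(\psi)=\lim_{R\to\infty}\delta_\psi(R)/R^2$.
\end{definition}

The limit exists by Lemma \ref{lem:excess}. It does not change when a bounded function is added to $\psi$. Fix a smooth radial probability density $\chi$ supported in the unit ball, and put
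\[
 \lambda=(\log|T|^2)*\chi .
\]

\begin{theorem}\label{thm:sampling}
Let $\varphi$ be a Fock weight. A uniformly flat hypersurface $W$ is sampling if and only if $E(\varphi-\lambda)>0$.
\end{theorem}

The condition has a geometric meaning. By Poletsky's theorem \cite{Pol},
\[
 \delta_{\varphi-\lambda}(a,R)=\sup_\Gamma\frac1\pi\int_{|\zeta|<1}\log\frac1{|\zeta|}\;\Gamma^*(\ddb\lambda-\ddb\varphi),
\]
where $\Gamma$ runs over the closed analytic discs in $B(a,R)$ centered at $a$. Thus every point must be the center of a disc of size $R$ on which the smoothed counting function of $W$ exceeds the characteristic of $\varphi$ by a fixed multiple of $R^2$.

The next theorem shows that, for $n\geqslant2$, the literal converse of each half of Theorem \ref{thm:osv} is false. It applies in particular to $\varphi=|z|^2$.

\begin{theorem}\label{thm:examples}
Let $n\geqslant2$ and let $\varphi$ be any Fock weight.
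\begin{enumerate}[1.]
\item For every $t>1$ there is a uniformly flat hypersurface $W$ with $D^+(W)=D^-(W)=t$ that is both interpolating and sampling.
\item There is a uniformly flat sampling hypersurface $W$ with $D^-(W)<1$.
\end{enumerate}
\end{theorem}

The method also gives a converse to H\"ormander's theorem. The converse results in \cite{Ber,DNW,DNWZ,Mat} assume an estimate for an infinite family of weights. We assume it for one weight, with an arbitrary constant. We say that $\psi\in C^2(\C^n)$ has \emph{bounded Levi form} if $-C\omega\leqslant\ddb\psi\leqslant C\omega$.

\begin{theorem}\label{thm:closed}
Let $\psi$ have bounded Levi form. The operator $\bar\partial$ on functions in $L^2(\C^n,e^{-\psi})$ has closed range if and only if one of the following holds:
\begin{enumerate}[1.]
\item there are $\gamma>0$ and a smooth $\psi'$ such that $\psi-\psi'$ is bounded and $\ddb\psi'\geqslant\gamma\omega$;
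\item $E(\psi)>0$.
\end{enumerate}
In the second case $A^2(\psi)=\{0\}$. If $A^2(\psi)\ne\{0\}$ and
\begin{equation}\label{equ:gap}
 \gamma\dist(u,A^2(\psi))^2\leqslant\|\bar\partial u\|_\psi^2,\qquad u\in C_c^\infty(\C^n),
\end{equation}
for some $\gamma>0$, then the first case holds with the same $\gamma$.
\end{theorem}

Section \ref{sec:prelim} collects estimates for weights and hypersurfaces. Theorem \ref{thm:main} is proved in Section \ref{sec:interpolation}, and Theorems \ref{thm:sampling} and \ref{thm:closed} in Section \ref{sec:sampling}. Section \ref{sec:examples} constructs hypersurfaces with a prescribed potential and proves Theorem \ref{thm:examples}.

\section{Preliminaries}\label{sec:prelim}

The letters $c,C$ denote positive constants that never depend on the centers of the balls involved. The norm of a form $\sum\alpha_jd\bar z_j$ is $(\sum|\alpha_j|^2)^{1/2}$, and likewise for $(1,0)$-forms. We write $\varrho(z)=(1+|z|^2)^{1/2}$.

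\subsection{Existence theorems}

We use H\"ormander's theorem in the following form \cite[Chapter VIII]{Dem}. If $\ddb\psi\geqslant\gamma\omega$ with $\gamma>0$ on a pseudoconvex domain, then every $\bar\partial$-closed $(0,1)$-form $\alpha$ of finite norm equals $\bar\partial w$ with $\gamma\|w\|_\psi^2\leqslant\|\alpha\|_\psi^2$.

We also use two cases of the Ohsawa--Takegoshi theorem \cite{OT,GZ}.
\begin{enumerate}[(OT1)]
\item If $v$ is plurisubharmonic on $B(a,R)$ and $v(a)>-\infty$, there is a holomorphic $g$ on this ball with $g(a)=1$ and $\int|g|^2e^{-v}dV\leqslant C_nR^{2n}e^{-v(a)}$.
\item Let $t$ be holomorphic on a ball, with $|t|<1$ and $dt\neq0$ on $\{t=0\}$. Every holomorphic $f$ on $\{t=0\}$ has an extension $F$ to the ball with $\int|F|^2dV\leqslant C\int_{\{t=0\}}|f|^2|dt|^{-2}d\sigma$.
\end{enumerate}

\subsection{Weights with bounded Levi form}

Let $\psi$ have bounded Levi form. If $f$ is holomorphic, then $\log|f|^2-\psi+C|z-a|^2$ is subharmonic. Hence
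\begin{equation}\label{equ:submean}
 |f(a)|^2e^{-\psi(a)}\leqslant C\int_{B(a,1)}|f|^2e^{-\psi}dV .
\end{equation}
Since $\Delta\psi$ is bounded, so are $\psi*\chi-\psi$ and, for fixed $r$, $\psi_{[r]}-\psi$. Finally, there are holomorphic functions $h_a$ with
\begin{equation}\label{equ:gauge}
 |\psi-2\operatorname{Re}h_a|+|d(\psi-2\operatorname{Re}h_a)|\leqslant C\quad\text{on }B(a,2).
\end{equation}
The first bound is the $\partial\bar\partial$-lemma with uniform estimates \cite{Lin,OSV}, applied on $B(a,3)$. The second follows from the interior gradient estimate for the Laplacian.

\begin{lemma}\label{lem:average}
Let $\psi$ have bounded Levi form and let $u$ be plurisubharmonic on $\C^n$. Suppose that $u-\psi\leqslant C$ everywhere, and that $u-\psi\geqslant-C$ at some point of every ball of radius $R_0$. Then $u*\chi-\psi$ is bounded, and
\[
 \Le_\xi u_{[r]}(z)=\Le_\xi\psi_{[r]}(z)+O(1/r)
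\]
as $r\to\infty$, uniformly in $z$ and in unit vectors $\xi$.
\end{lemma}

\begin{proof}
Put $h=u-\psi$, so that $\Delta h\geqslant-C$. Given $a$, choose $b\in B(a,R_0)$ with $h(b)\geqslant-C$. The mean of $h$ over $B(b,R_0+1)$ is then bounded below. As $h\leqslant C$, we obtain $\int_{B(a,1)}|h|\,dV\leqslant C$. This gives the first assertion.

Choose cut-off functions $0\leqslant\theta_r\leqslant1$ with uniformly bounded second derivatives, equal to $1$ on $B(z,r)$ and supported in $B(z,r+1)$. Then
\[
 \int\theta_r\,\Le_\xi u=\int\theta_r\,\Le_\xi\psi\,dV+\int h\,\Le_\xi\theta_r\,dV
 =\int_{B(z,r)}\Le_\xi\psi\,dV+O(r^{2n-1}).
\]
The mass of the positive measure $\Le_\xi u$ on $B(z,r)$ lies between its integrals against $\theta_{r-1}$ and $\theta_r$. Dividing by the volume of the ball completes the proof.
\end{proof}

\subsection{The potential of a hypersurface}

Let $\varphi$ be a Fock weight. We say that $W$ has \emph{bounded area} if $\sup_a\sigma(B(a,1))<\infty$. Since $\Delta\log|T|^2=4\pi\sigma$, this is equivalent to $D^+(W)<\infty$. In this case \eqref{equ:submean} gives $\|F\|_W\leqslant C\|F\|_\varphi$, and both $\lambda$ and
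\[
 \psi_W:=\varphi-\lambda
\]
have bounded Levi form. Another choice of $\chi$ changes $\lambda$ by a bounded function, as one sees by convolving with both densities.

For holomorphic $g$ we have
\begin{equation}\label{equ:division}
 |Tg|^2e^{-\varphi}\leqslant|g|^2e^{-\psi_W},\qquad
 |g(z)|^2e^{-\psi_W(z)}\leqslant C\int_{B(z,1)}|Tg|^2e^{-\varphi}dV .
\end{equation}
The first inequality follows from $\log|T|^2\leqslant\lambda$. The second follows from Jensen's inequality and
$\log|g|^2-\psi_W\leqslant(\log|Tg|^2-\varphi)*\chi+C$.

Now let $W$ be uniformly flat. In a ball of fixed radius $r_0$ about any $w\in W$, it is the graph of a uniformly bounded holomorphic function over its tangent hyperplane \cite{OSV}. So $W$ has bounded area, and on $B(w,r_0)$ it has a defining function $t_w$ with $|t_w|\leqslant C$ and $|dt_w(w)|=1$. We may assume that $\chi$ is supported in $B(0,r_0)$. Since $\log|T/t_w|^2$ is pluriharmonic,
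\begin{equation}\label{equ:flat}
 |dT(w)|^2e^{-\lambda(w)}=\exp\bigl(-(\log|t_w|^2*\chi)(w)\bigr)\geqslant c,\qquad w\in W.
\end{equation}

\begin{lemma}\label{lem:glue}
Let $W$ be uniformly flat and $f\in A^2(W,\varphi)$. There are a smooth extension $\widetilde f$ of $f$ and a smooth $\bar\partial$-closed form $\alpha$ such that
\[
 \bar\partial\widetilde f=T\alpha,\qquad
 \|\widetilde f\|_\varphi+\|\alpha\|_{\psi_W}\leqslant C\|f\|_W .
\]
If $F\in A^2(\varphi)$ extends $f$, then $(F-\widetilde f)/T$ is smooth and lies in $L^2(e^{-\psi_W})$.
\end{lemma}

\begin{proof}
Take a partition of unity $(\vartheta_b)$ consisting of lattice translates of one smooth function, with $\vartheta_b$ supported in $B(b,1)$. Apply \eqref{equ:gauge} to $\varphi$ and to $\lambda$. By \eqref{equ:flat} and (OT2), there are holomorphic extensions $F_b$ of $f$ to $B(b,2)$ with
\[
 \int_{B(b,2)}|F_b|^2e^{-\varphi}dV\leqslant C\int_{W\cap B(b,2)}|f|^2e^{-\varphi}d\sigma .
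\]
Here $F_b=0$ if the ball misses $W$. Put $\widetilde f=\sum\vartheta_bF_b$. Then
\[
 \alpha=\sum_b\frac{F_b-F_{b'}}T\,\bar\partial\vartheta_b\quad\text{on }B(b',1),
 \qquad
 \frac{F-\widetilde f}T=\sum_b\vartheta_b\frac{F-F_b}T .
\]
The quotients in both sums are holomorphic. Estimate them by \eqref{equ:division} and sum over the lattice.
\end{proof}

\section{The converse to the interpolation theorem}\label{sec:interpolation}

The proof of Theorem \ref{thm:main} has three steps. Interpolation first yields an approximation inequality for the functions vanishing on $W$. Testing it on an extremal function then gives concentration at a point and a lower bound for a Levi form. Averaging over large balls turns these two facts into the density inequality.

Throughout this section, we write
\[
 \I(\varphi)=\{f\in A^2(\varphi):f|_W=0\},\qquad
 [\theta]=\sup_{\C^n}\max\{|\partial\theta|,|\bar\partial\theta|\}.
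\]

\subsection{An approximation inequality}

We do not yet know that $W$ has bounded area. The following lemma serves as a substitute. It says that a function vanishing on $W$ has little mass where $W$ is dense.

\begin{lemma}\label{lem:area}
Let $\varphi$ be a Fock weight. For $f\in\I(\varphi)$ and $r\geqslant1$,
\[
 \int_{\C^n}\sigma(B(z,r))\,|f(z)|^2e^{-\varphi(z)}dV(z)\leqslant Cr^{2n}\|f\|_\varphi^2 .
\]
\end{lemma}

\begin{proof}
Assume $f\ne0$ and put $h=|f|^2e^{-\varphi}$. Then $\Delta\log h\geqslant4\pi\sigma-C\,dV$. At a point with $h(z)>0$, Jensen's formula reads
\[
 (\log h)_{[2r]}(z)-\log h(z)=\int G\,\Delta\log h .
\]
The kernel $G$ is non-negative and supported in $\overline{B(z,2r)}$. By scaling, $G\geqslant cr^{2-2n}$ on $B(z,r)$ and $\int G\,dV\leqslant Cr^2$. Concavity of the logarithm now gives
\[
 cr^{2-2n}\sigma(B(z,r))-Cr^2\leqslant\log\frac{h_{[2r]}(z)}{h(z)}\leqslant\frac{h_{[2r]}(z)}{h(z)} .
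\]
Multiply by $h(z)$ and integrate, using $\int h_{[2r]}\,dV=\int h\,dV$.
\end{proof}

The next proposition plays the role of \cite[Proposition 5.2]{LMNZ}.

\begin{proposition}\label{prop:approximation}
Let $\varphi$ be a Fock weight and let $W$ be interpolating. There is $\gamma>0$ such that
\begin{equation}\label{equ:approximation}
 \gamma\dist(\theta f,\I(\varphi))^2\leqslant[\theta]^2\|f\|_\varphi^2,
 \qquad f\in\I(\varphi),\quad\theta\in C_c^\infty(\C^n),
\end{equation}
where the distance is taken in $L^2(e^{-\varphi})$.
\end{proposition}

\begin{proof}
1. The space $A^2(W,\varphi)$ is complete. Indeed, $L^2$ convergence implies locally uniform convergence by the sub-mean value inequality on analytic sets, and locally uniform limits of holomorphic functions on a reduced complex space are holomorphic. Restriction, defined on $\{F\in A^2(\varphi):\|F\|_W<\infty\}$, is a closed surjective operator. By the open mapping theorem, every element of $A^2(W,\varphi)$ has an extension whose norm is at most a fixed multiple of its own.

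2. We may assume $\I(\varphi)\neq\{0\}$. For $0<\eta\leqslant1$, define $q\geqslant0$ by
\[
 e^{q(z)}=1+\int_We^{-\eta\varrho(z-w)}d\sigma(w)
 \leqslant1+\sum_{r=1}^\infty e^{-\eta(r-1)}\sigma(B(z,r)).
\]
Lemma \ref{lem:area} shows that
\begin{equation}\label{equ:q}
 \|f\|_{\varphi-q}\leqslant C_\eta\|f\|_\varphi,\qquad f\in\I(\varphi).
\end{equation}
In particular $q$ is finite somewhere. It is then locally bounded, because $\varrho$ is Lipschitz. The first and second derivatives of $e^{-\eta\varrho}$ are bounded by $C_n\eta e^{-\eta\varrho}$. Hence $q$ is $C^2$ with second derivatives $O(\eta)$. Fix $\eta$ so small that $\ddb(\varphi-q)\geqslant m_1\omega/2$. Note also that $\sigma(B(z,1))\leqslant Ce^{q(z)}$.

3. By H\"ormander's theorem and \eqref{equ:q}, there is $w$ with
\[
 \bar\partial w=f\bar\partial\theta,\qquad\|w\|_{\varphi-q}\leqslant C[\theta]\|f\|_\varphi .
\]
Then $F=\theta f-w$ belongs to $A^2(\varphi)$. For $b\in W$, the entire function
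$F-\theta(b)f=(\theta-\theta(b))f-w$ takes the value $F(b)$ at $b$. Therefore \eqref{equ:submean} gives
\[
 |F(b)|^2e^{-\varphi(b)}\leqslant C\int_{B(b,1)}\bigl([\theta]^2|f|^2+|w|^2\bigr)e^{-\varphi}dV .
\]
Integrating over $W$, we find
\[
 \|F\|_W^2\leqslant C\bigl([\theta]^2\|f\|_{\varphi-q}^2+\|w\|_{\varphi-q}^2\bigr)\leqslant C[\theta]^2\|f\|_\varphi^2 .
\]
By Step 1, $F|_W$ has an extension $F'$ with $\|F'\|_\varphi\leqslant C[\theta]\|f\|_\varphi$. Now $F-F'\in\I(\varphi)$ and $\theta f-(F-F')=w+F'$. This proves \eqref{equ:approximation}.
\end{proof}

\subsection{The extremal function as a test function}

In this subsection the weight need not be plurisubharmonic. We also allow $W=\varnothing$, in which case $T=1$.

\begin{proposition}\label{prop:key}
Let $\varphi$ have bounded Levi form. Assume that $\I=\I(\varphi)$ is non-zero and satisfies \eqref{equ:approximation}. Put
\[
 K(a)=\sup\{|f(a)|^2:f\in\I,\ \|f\|_\varphi\leqslant1\}.
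\]
Then
\begin{equation}\label{equ:levi}
 \ddb\log K\geqslant\ddb\log|T|^2+\gamma\omega
\end{equation}
as currents, and the hypotheses of Lemma \ref{lem:average} hold for $u=\log K$ and $\psi=\varphi$.
\end{proposition}

\begin{proof}
We have $K=\sum|e_j|^2$ for an orthonormal basis $(e_j)$ of $\I$. Thus $\log K$ is plurisubharmonic, and $\{K=0\}$ is a proper analytic subset containing $W$. Fix $a$ with $K(a)>0$. Let $k_a\in\I$ be the extremal function at $a$, that is, the unit vector with
\[
 \langle f,k_a\rangle=f(a)/\sqrt{K(a)},\qquad f\in\I .
\]
Choose a smooth function $0\leqslant\kappa\leqslant1$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $R\geqslant1$ set $\kappa_R=\kappa(R^{-1}\log\varrho)$. Then $|d\kappa_R|\leqslant C/(R\varrho)$.

1. We first show that $\I_0=\{f\in\I:\|\varrho f\|_\varphi<\infty\}$ is dense in $\I$ and contains $k_a$. Let $\Pi$ be the orthogonal projection of $L^2(e^{-\varphi})$ onto $\I$. For real $\theta\in C_c^\infty$, inequality \eqref{equ:approximation} bounds the operator $(1-\Pi)\theta\Pi$ and hence its adjoint $\Pi\theta(1-\Pi)$. Taking the difference gives
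\[
 \|\theta\Pi-\Pi\theta\|\leqslant2\gamma^{-1/2}[\theta].
\]
Take $\theta=\varrho\kappa_R$, for which $[\theta]$ is bounded independently of $R$. By Fatou's lemma, $\Pi\beta\in\I_0$ for every compactly supported $\beta\in L^2$. These functions are dense in $\I$. By the mean value property, $k_a$ is a multiple of $\Pi(e^\varphi\mathbf 1_{B(a,1)})$.

2. Let $|\xi|=1$ and $\ell(z)=\sum(z_j-a_j)\bar\xi_j$. For $f\in\I_0$, the function $\ell f$ lies in $\I$ and vanishes at $a$. Hence
\[
 \langle f,\bar\ell k_a\rangle=\langle\ell f,k_a\rangle=0 .
\]
By Step 1, $\bar\ell k_a$ is orthogonal to $\I$, so its distance to $\I$ equals its norm. Apply \eqref{equ:approximation} with $f=k_a$ and $\theta=\bar\ell\kappa_R$. As $R\to\infty$, we have $[\theta]\to1$ and $\theta k_a\to\bar\ell k_a$ in norm. We conclude that
\begin{equation}\label{equ:moment}
 \|\ell k_a\|_\varphi^2\leqslant1/\gamma .
\end{equation}

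3. Choose the orthonormal basis with $e_1=k_a$, so that $e_j(a)=0$ for $j>1$. Differentiating $\log\sum|e_j|^2$ gives Bergman's formula
\[
 \Le_\xi\log K(a)=\frac1{K(a)}\sup\{|\partial_\xi f(a)|^2:f\in\I,\ f(a)=0,\ \|f\|_\varphi\leqslant1\}.
\]
By \eqref{equ:moment}, the function $\sqrt\gamma\,\ell k_a$ is admissible, and its derivative at $a$ in the direction $\xi$ is $\sqrt{\gamma K(a)}$. So $\Le_\xi\log K(a)\geqslant\gamma$.

It follows that $\log(K/|T|^2)-\gamma|z|^2$ is plurisubharmonic outside $\{K=0\}$. It is locally bounded above on $\C^n$, since the map $f\mapsto f/T$ from $\I$ to $\mathcal O(\C^n)$ is continuous by the closed graph theorem. It therefore extends plurisubharmonically across $\{K=0\}$, which proves \eqref{equ:levi}.

4. By \eqref{equ:submean}, $Ke^{-\varphi}\leqslant C$. Summing \eqref{equ:moment} over the coordinate directions gives
\[
 \int_{\C^n}|z-a|^2|k_a|^2e^{-\varphi}dV\leqslant n/\gamma .
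\]
Hence the probability measure $|k_a|^2e^{-\varphi}dV$ has mass at least $1/2$ in $B(a,\sqrt{2n/\gamma})$. Since $|k_a|^2\leqslant K$, we have $Ke^{-\varphi}\geqslant c$ at some point of this ball, where $c$ depends only on $n$ and $\gamma$. The points $a$ with $K(a)>0$ are dense, so we may take $R_0=\sqrt{2n/\gamma}+1$.
\end{proof}

\begin{remark}
The relation between Hankel operators, mean oscillation against $|k_a|^2$, and the Bergman metric is classical; see \cite{BBCZ}. Here it is applied to the kernel of the subspace $\I$, for which no estimates are known in advance.
\end{remark}

\subsection{Proof of the converse}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:approximation}, we may apply Proposition \ref{prop:key}. Average \eqref{equ:levi} over $B(z,r)$ and use Lemma \ref{lem:average}. For unit vectors $\xi$, this gives
\[
 \Le_\xi(\log|T|^2)_{[r]}(z)+\gamma\leqslant\Le_\xi\varphi_{[r]}(z)+O(1/r),
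\]
uniformly in $z$ and $\xi$. Since $m_1\leqslant\Le_\xi\varphi_{[r]}\leqslant m_2$, we obtain $D^+(W)\leqslant1-\gamma/m_2<1$.
\end{proof}

\section{Sampling and the converse to H\"ormander's estimate}\label{sec:sampling}

\subsection{The excess of a weight}

We first show that positivity of the excess can be tested at a single radius.

\begin{lemma}\label{lem:excess}
For continuous $\psi$ and $R>R_0>0$,
\[
 \delta_\psi(R)\geqslant\frac{(R-R_0)^2}{R_0^2}\,\delta_\psi(R_0).
\]
Consequently $E(\psi)$ exists and equals $\sup_R\delta_\psi(R)/R^2$.
\end{lemma}

\begin{proof}
We may assume $\delta_\psi(R_0)>0$. Take $0<\varepsilon<\delta_\psi(R_0)/R_0^2$. Let $v\leqslant\psi$ be plurisubharmonic on $B(a,R)$, and put $h=v-\psi-\varepsilon|z-a|^2$. It suffices to prove $h(a)\leqslant-\varepsilon(R-R_0)^2$.

This bound holds for $h(z)$ whenever $|z-a|\geqslant R-R_0$. If it fails at $a$, then $h$ attains its maximum at a point $b$ with $B(b,R_0)\subset B(a,R)$. The function
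\[
 v'=v-h(b)-\varepsilon\bigl(|z-a|^2-|z-b|^2\bigr)-\varepsilon R_0^2
\]
is plurisubharmonic. It satisfies $v'\leqslant\psi$ on $B(b,R_0)$ and $v'(b)=\psi(b)-\varepsilon R_0^2$. This contradicts the choice of $\varepsilon$.
\end{proof}

\begin{proposition}\label{prop:coercive}
Let $\psi$ have bounded Levi form. The following are equivalent.
\begin{enumerate}[a)]
\item $\|u\|_\psi\leqslant C\|\bar\partial u\|_\psi$ whenever $u$ and $\bar\partial u$ lie in $L^2(e^{-\psi})$.
\item For all $a\in\C^n$, $r\geqslant1$ and $g\in\mathcal O(B(a,r+3))$,
\[
 \int_{B(a,r)}|g|^2e^{-\psi}dV\leqslant C\int_{B(a,r+3)\setminus B(a,r)}|g|^2e^{-\psi}dV .
\]
\item $E(\psi)>0$.
\end{enumerate}
\end{proposition}

\begin{proof}
To pass from a) to b), multiply $g$ by a cut-off function.

Assume b), and let $R=1+3j$ with $j$ a positive integer. Let $v\leqslant\psi$ be plurisubharmonic on $B(a,R)$ with $v(a)>-\infty$. Take $g$ as in (OT1), and set $M(r)=\int_{B(a,r)}|g|^2e^{-\psi}dV$. By b), $M(r+3)\geqslant(1+c)M(r)$. Together with \eqref{equ:submean}, this gives
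\[
 c'(1+c)^je^{-\psi(a)}\leqslant M(R)\leqslant C_nR^{2n}e^{-v(a)} .
\]
For large $j$ we obtain $\delta_\psi(R)\geqslant1$, and c) follows from Lemma \ref{lem:excess}.

Assume c). Let $b$ run over a lattice whose unit balls cover $\C^n$, and write $B_b=B(b,R+2)$. H\"ormander's theorem with the weight $\psi+C|z-b|^2$ gives a decomposition $u=g_b+w_b$ on $B_b$, where $g_b$ is holomorphic and
\[
 \int_{B_b}|w_b|^2e^{-\psi}dV\leqslant C_R\int_{B_b}|\bar\partial u|^2e^{-\psi}dV .
\]
For $a\in B(b,1)$, use $\log|g_b|^2$ minus a constant as a competitor in $\delta_\psi(a,R)$. With \eqref{equ:submean}, we get
\[
 |g_b(a)|^2e^{-\psi(a)}\leqslant e^{-\delta_\psi(R)}\sup_{B(a,R)}|g_b|^2e^{-\psi}
 \leqslant Ce^{-\delta_\psi(R)}\int_{B_b}|g_b|^2e^{-\psi}dV .
\]
Integrate over $B(b,1)$ and sum over $b$. For $R\geqslant1$ the result is
\[
 \|u\|_\psi^2\leqslant CR^{2n}e^{-\delta_\psi(R)}\|u\|_\psi^2+C_R'\|\bar\partial u\|_\psi^2,
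\]
with $C$ independent of $R$. By c), the first term on the right can be absorbed when $R$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:closed}]
In the first case, H\"ormander's theorem for $\psi'$ shows that the range consists of all $\bar\partial$-closed forms of finite norm, so it is closed. In the second case, Proposition \ref{prop:coercive} shows that the range is closed and that $A^2(\psi)=\{0\}$.

Conversely, closed range means that \eqref{equ:gap} holds on the whole domain of $\bar\partial$ for some $\gamma>0$. If $A^2(\psi)=\{0\}$, this is condition a) above, and so $E(\psi)>0$. If $A^2(\psi)\ne\{0\}$, then \eqref{equ:gap} with $u=\theta f$ gives \eqref{equ:approximation} for $W=\varnothing$. By Proposition \ref{prop:key} and Lemma \ref{lem:average}, the function $\psi'=(\log K)*\chi$ has the required properties.
\end{proof}

\subsection{Proof of the sampling criterion}

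\begin{proposition}\label{prop:necessary}
Let $\varphi$ be a Fock weight. If $W$ has bounded area and is sampling, then $E(\psi_W)>0$ and $D^+(W)>1$.
\end{proposition}

\begin{proof}
1. We verify condition b) of Proposition \ref{prop:coercive} for $\psi_W$. Denote the integral over the shell by $S$. Choose a cut-off function $0\leqslant\theta\leqslant1$ with $[\theta]\leqslant C$, equal to $1$ on $B(a,r+1)$ and supported in $B(a,r+2)$. By H\"ormander's theorem and \eqref{equ:division},
\[
 \theta Tg=F+w,\qquad F\in A^2(\varphi),\qquad\|w\|_\varphi^2\leqslant CS .
\]
For $b\in W$, the function $F-\theta(b)Tg=(\theta-\theta(b))Tg-w$ is holomorphic on $B(b,1)$ and equals $F(b)$ at $b$. Here $\theta(b)Tg$ is read as zero if $\theta(b)=0$. On $B(b,1)$, the factor $\theta-\theta(b)$ vanishes outside the shell. Thus \eqref{equ:submean} and the area bound give $\|F\|_W^2\leqslant CS$.

Since $W$ is sampling, it follows that $\|\theta Tg\|_\varphi^2\leqslant CS$. The second inequality in \eqref{equ:division} now gives b). Hence $E(\psi_W)>0$.

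2. Suppose that $D^+(W)\leqslant1$, and let $\varepsilon>0$. For some $r$ we have
$\ddb(\varphi-\log|T|^2)_{[r]}\geqslant-\varepsilon\omega$. The same bound holds for the convolution with $\chi$, namely $\psi'=(\varphi*\chi-\lambda)_{[r]}$, and $\psi'-\psi_W$ is bounded. The competitor $\psi'+\varepsilon(|z-a|^2-R^2)$ shows that $E(\psi_W)=E(\psi')\leqslant\varepsilon$. As $\varepsilon$ is arbitrary, this contradicts Step 1.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sampling}]
Necessity is contained in Proposition \ref{prop:necessary}. Assume $E(\psi_W)>0$ and let $F\in A^2(\varphi)$. The area bound gives $\|F\|_W\leqslant C\|F\|_\varphi$. Apply Lemma \ref{lem:glue} to $f=F|_W$ and put $u=(F-\widetilde f)/T$. Then $\bar\partial u=-\alpha$. By \eqref{equ:division} and Proposition \ref{prop:coercive},
\[
 \|F\|_\varphi\leqslant\|\widetilde f\|_\varphi+\|u\|_{\psi_W}
 \leqslant\|\widetilde f\|_\varphi+C\|\alpha\|_{\psi_W}\leqslant C\|F\|_W .\qedhere
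\]
\end{proof}

Our results on interpolation can now be collected in one statement.

\begin{theorem}\label{thm:summary}
Let $\varphi$ be a Fock weight. An interpolating hypersurface $W$ satisfies $D^+(W)<1$ if $\I(\varphi)\neq\{0\}$, and $D^+(W)>1$ if $\I(\varphi)=\{0\}$. For a uniformly flat hypersurface $W$, the following are equivalent:
\begin{enumerate}[1.]
\item $D^+(W)<1$;
\item $W$ is interpolating and $\I(\varphi)\neq\{0\}$;
\item $W$ is interpolating and is not sampling.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $W$ be interpolating. The case $\I(\varphi)\ne\{0\}$ is Theorem \ref{thm:main}. If $\I(\varphi)=\{0\}$ and $D^+(W)<\infty$, then restriction is a bounded bijection from $A^2(\varphi)$ onto $A^2(W,\varphi)$. So $W$ is sampling, and $D^+(W)>1$ by Proposition \ref{prop:necessary}. The equivalences follow from these facts and Theorem \ref{thm:osv}, since sampling implies $\I(\varphi)=\{0\}$.
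\end{proof}

\section{Hypersurfaces with a prescribed potential}\label{sec:examples}

To prove Theorem \ref{thm:examples}, we need uniformly flat hypersurfaces for which $\lambda$ is prescribed up to a bounded function. We obtain them by carrying out Donaldson's construction \cite{Don} on $\C^n$. Its local ingredient is the holomorphic case of \cite[Theorem 20]{Don}.

\begin{theorem}[Donaldson]\label{thm:donaldson}
There is $\nu>0$, depending only on $n$, with the following property. If $f$ is holomorphic on $B(0,2n)$, $|f|\leqslant1$ and $0<\varepsilon\leqslant1/4$, then for some $t\in\C$ with $|t|\leqslant\varepsilon$,
\[
 |f-t|+|df|\geqslant\varepsilon\,(\log(1/\varepsilon))^{-\nu}\quad\text{on }B(0,1).
\]
\end{theorem}

\begin{proposition}\label{prop:construction}
For every Fock weight $\phi$ there is a uniformly flat hypersurface $W=\{T=0\}$ such that $\lambda-\phi$ is bounded and
\[
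 \Le_\xi(\log|T|^2)_{[r]}(z)=\Le_\xi\phi_{[r]}(z)+O(1/r),
\]
uniformly in $z$ and in unit vectors $\xi$.
\end{proposition}

\begin{proof}
1. For entire $F$, put
\[
 \tau_F=\bigl(|F|+|\partial F-F\partial\phi|\bigr)e^{-\phi/2}.
\]
At each point this is a seminorm in $F$. Take $h_b$ as in \eqref{equ:gauge} for $\phi$. On $B(b,2)$, the function $\tau_F$ is uniformly comparable to $|Fe^{-h_b}|+|d(Fe^{-h_b})|$.

Let $m>0$ satisfy $\ddb\phi\geqslant2m\omega$. Cut off $e^{h_b}$ inside $B(b,1)$, and correct it by H\"ormander's theorem with the weight $\phi-m|z-b|^2+n\log|z-b|^2$. This gives an entire function $P_b$ with $P_b(b)=e^{h_b(b)}$ and
\[
 \int|P_b|^2e^{-\phi+m|z-b|^2/2}dV\leqslant C .
\]
By \eqref{equ:submean} and Cauchy's estimates,
\begin{equation}\label{equ:peak}
 \tau_{P_b}(z)\leqslant Ce^{-c|z-b|^2},
\end{equation}
and there is a fixed $0<\rho<1/(2n)$ such that $|P_be^{-h_b}-1|\leqslant1/2$ on $B(b,2n\rho)$. On this ball, $\tau_F$ is comparable to $|F/P_b|+|d(F/P_b)|$.

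Choose a lattice $\Lambda$ such that the balls $B(b,\rho)$, $b\in\Lambda$, cover $\C^n$. By \eqref{equ:peak}, $\sum_{b\in\Lambda}\tau_{P_b}\leqslant C_1$ for some $C_1\geqslant2$. After rescaling, Theorem \ref{thm:donaldson} gives $0<c_1\leqslant1$ with the following property. If $\tau_F\leqslant C_1$, $b\in\Lambda$ and $0<\varepsilon\leqslant1/4$, then for some $|t|\leqslant\varepsilon$,
\begin{equation}\label{equ:local}
 \tau_{F-tP_b}\geqslant4c_1\varepsilon\,(\log(1/\varepsilon))^{-\nu}\quad\text{on }B(b,\rho).
\end{equation}

2. Define
\[
 \varepsilon_1=1/4,\qquad\eta_j=c_1\varepsilon_j(\log(1/\varepsilon_j))^{-\nu},\qquad
 \varepsilon_{j+1}=\eta_j/C_1\leqslant\varepsilon_j/2 .
\]
The numbers $x_j=\log(1/\varepsilon_j)$ satisfy $x_{j+1}\leqslant x_j+C\sqrt{x_j}$. Hence $x_j\leqslant Cj^2$ and $\eta_j/\varepsilon_j\geqslant cj^{-2\nu}$.

Split $\Lambda$ into the cosets $\Lambda_1,\ldots,\Lambda_J$ of $N\Lambda$, where $J=N^{2n}$. By \eqref{equ:peak}, we can fix $N$ so large that, for all $j\leqslant J$ and $b\in\Lambda_j$,
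\begin{equation}\label{equ:same}
 \sum_{b'\in\Lambda_j\setminus\{b\}}\tau_{P_{b'}}\leqslant Ce^{-cN^2}\leqslant\eta_j/\varepsilon_j\quad\text{on }B(b,\rho).
\end{equation}
Starting from $T_0=0$, put
\[
 T_j=T_{j-1}-\sum_{b\in\Lambda_j}t_bP_b,
\]
where $t_b$ is given by \eqref{equ:local} for $F=T_{j-1}$ and $\varepsilon=\varepsilon_j$. All coefficients have modulus less than $1$, so $\tau_{T_j}\leqslant C_1$ at every stage. Let $T=T_J$. For $b\in\Lambda_j$, estimates \eqref{equ:local} and \eqref{equ:same} give
\[
 \tau_T\geqslant4\eta_j-\eta_j-C_1\sum_{i>j}\varepsilon_i\geqslant\eta_j\quad\text{on }B(b,\rho).
\]
Thus $\eta_J\leqslant\tau_T\leqslant C_1$ on $\C^n$.

3. For $w\in W=\{T=0\}$, the function $Te^{-h_w}$ is uniformly bounded on $B(w,2)$, and its differential at $w$ is uniformly bounded below. So $W$ is smooth, and every $w'\in W$ lies within $C|w'-w|^2$ of the tangent hyperplane at $w$. By \cite[Theorem 4.18]{Fed}, $W$ is uniformly flat.

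Finally, $|T|^2e^{-\phi}\leqslant C$. By Cauchy's estimates and the lower bound for $\tau_T$, we have $|T|^2e^{-\phi}\geqslant c$ at some point of every unit ball. Lemma \ref{lem:average} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:examples}]
1. Apply Proposition \ref{prop:construction} to $\phi=t\varphi$. Then $D^\pm(W)=t$. Up to a bounded function, $\psi_W$ equals $\psi=(1-t)\varphi$, and $\ddb\psi\leqslant-\mu\omega$ with $\mu=(t-1)m_1$. The sub-mean value inequality on linear discs gives $\delta_\psi(R)\geqslant\mu R^2$. So $W$ is sampling by Theorem \ref{thm:sampling}.

For a compactly supported smooth $(0,1)$-form $\beta$, the Bochner--Kodaira identity reads
\[
 \|\bar\partial\beta\|_\psi^2+\|\bar\partial^*\beta\|_\psi^2
 =\sum_{j,k}\|\partial\beta_j/\partial\bar z_k\|_\psi^2+\int\sum_{j,k}\psi_{j\bar k}\beta_j\bar\beta_k\,e^{-\psi}dV .
\]
Integration by parts gives
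$\|\partial\beta_j/\partial\bar z_k\|_\psi^2\geqslant-\int\psi_{k\bar k}|\beta_j|^2e^{-\psi}dV$. Let $H$ be the Levi matrix of $\psi$. Each eigenvalue of $H-(\operatorname{tr}H)\mathrm{Id}$ is minus a sum of $n-1$ eigenvalues of $H$. Therefore
\[
 \|\bar\partial\beta\|_\psi^2+\|\bar\partial^*\beta\|_\psi^2\geqslant(n-1)\mu\|\beta\|_\psi^2 .
\]
The Euclidean metric is complete, so this estimate extends to the common domain of $\bar\partial$ and $\bar\partial^*$. As $n\geqslant2$, every $\bar\partial$-closed $(0,1)$-form in $L^2(e^{-\psi})$ has a primitive in $L^2(e^{-\psi})$; see \cite[Chapter VIII]{Dem}.

Given $f\in A^2(W,\varphi)$, take $\widetilde f$ and $\alpha$ from Lemma \ref{lem:glue} and solve $\bar\partial u=\alpha$. The solution is smooth, and $\widetilde f-Tu$ is an extension of $f$ in $A^2(\varphi)$. Hence $W$ is interpolating.

2. Put $p=z_1\cdots z_n$, $q=(n-1)\log(1+|z|^2)$ and $s=|p|^2e^{-q}$. Then $0\leqslant s\leqslant|z_1|^2$. The second derivatives of $s$ are bounded, and its third derivatives tend to zero at infinity. Let $\kappa_0>0$ be the mean of $|p|^2$ over the unit sphere, and set
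\[
 \psi=Ls-|z|^2,\qquad L=2/\kappa_0 .
\]

We claim that $E(\psi)>0$. A direct computation gives
\[
 \Le_\xi s=|\partial_\xi p-p\,\partial_\xi q|^2e^{-q}-s\,\Le_\xi q .
\]
Since $n\geqslant2$, at each point $a$ some unit vector $\xi$ makes the first term vanish. For this vector, $\Le_\xi\psi(a)\leqslant-1$. If $\rho$ is large and $|a|\geqslant\rho$, then $\Le_\xi\psi\leqslant-1/2$ on $B(a,1)$. The disc $a+\zeta\xi$ then shows that $\delta_\psi(a,R)\geqslant1/2$ for $R>1$. If $|a|\leqslant\rho$, use the disc through $a$ in the $z_2$-direction instead. On it $s\leqslant\rho^2$, so $\delta_\psi(a,R)\geqslant R^2-L\rho^2$. Hence $\delta_\psi(R)\geqslant1/2$ for large $R$, and the claim follows from Lemma \ref{lem:excess}.

Next, the mean of the Levi matrix of $s$ over $B(0,r)$ is scalar, because $s$ is invariant under coordinate rotations and permutations. The mean of $s$ over the sphere of radius $r$ is $\kappa_0r^{2n}(1+r^2)^{1-n}$. By Green's formula, the scalar tends to $\kappa_0$. Thus
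\[
 \Le_\xi\psi_{[r]}(0)\longrightarrow L\kappa_0-1=1,
\]
uniformly in unit vectors $\xi$.

Choose $\varepsilon>0$ so small that $\phi=\varphi-\varepsilon\psi$ is a Fock weight, and take $W$ from Proposition \ref{prop:construction}. Then $\psi_W-\varepsilon\psi$ is bounded, so $W$ is sampling by Theorem \ref{thm:sampling}. On the other hand,
\[
 \Le_\xi(\log|T|^2)_{[r]}(0)=\Le_\xi\varphi_{[r]}(0)-\varepsilon+o(1).
\]
It follows that $D^-(W)\leqslant1-\varepsilon/m_2<1$.
\end{proof}

\begin{remark}
The extension in the first example is of Lefschetz type: it comes from the vanishing of first cohomology for a negatively curved weight in dimension at least two. L\'arusson \cite{Lar} used this mechanism to extend functions of slow growth on coverings of projective manifolds.
\end{remark}

\begin{remark}
For $0<t<1$, Proposition \ref{prop:construction} and Theorem \ref{thm:osv} also give interpolating hypersurfaces of density $t$. Hence, for $n\geqslant2$, a positive real number is the upper density of an interpolating hypersurface exactly when it differs from $1$. We have not described geometrically which sampling hypersurfaces are also interpolating, and we have treated only the exponent $2$.
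\end{remark}

\end{document}
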